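\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\we{\wedge}
\def\vp{\varphi}
\def\ve{\varepsilon}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\cO{\mathcal O}
\def\cF{\mathcal F}
\def\cL{\mathcal L}
\def\cD{\mathcal D}
\def\cM{\mathcal M}
\def\PH{\mathcal{PH}}
\def\bm{\mathbf m}
\def\ka{K\"ahler}
\def\ke{K\"ahler-Einstein}
\def\wpe{Weil-Pe\-ters\-son}

\begin{document}

\title[Weil-Petersson currents for non-uniruled families]{Weil-Petersson currents for families of non-uniruled K\"ahler manifolds and applications to moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact, weakly normal space carrying an effectively parameterized, polarized family of non-uniruled \ka\ manifolds is \ka. The fibers need not be projective or minimal, and they need not carry extremal metrics. For manifolds with $b_1=0$, every relatively compact open subset of the weakly normalized moduli space is \ka. The \ka\ forms come from a generalized \wpe\ current, built from fiberwise twisted \ke\ volume forms. This current extends, as a closed positive current, across arbitrary singular fibers.
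\end{abstract}

\maketitle

\section{Introduction}

Polarized compact \ka\ manifolds that are not uniruled have a Hausdorff coarse moduli space $\cM$, constructed by Fujiki \cite{Fuj} and Schumacher \cite{Sch84}. A basic question is whether this space is itself \ka. The known answers use distinguished metrics on the fibers. The generalized \wpe\ form of Fujiki and Schumacher \cite{FS} requires extremal metrics; see also \cite{DN}. It applies locally to minimal models, because classes close to a nef canonical class contain metrics of constant scalar curvature \cite{SD}.

In the projective case Viehweg \cite{Vie} proved quasi-projectivity when the canonical bundle is semiample, and Jiang \cite{Jia} recently treated the normalized moduli spaces of klt good minimal models. A general statement of Schumacher and Tsuji \cite{ST} was retracted. Koll\'ar \cite{Kol} had found separated moduli spaces of rational manifolds that contain smooth, proper, non-projective varieties, and these are not \ka. He raised the question of what happens for non-uniruled manifolds whose canonical bundle is not nef. Here we treat the \ka\ version of this question.

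Complex spaces are reduced. A \emph{polarization} of a proper map $f:X\to S$ consists of an open covering $(S_i)$ of $S$ and \ka\ forms on the $f^{-1}(S_i)$ that differ, locally over $S$, by $dd^c$ of smooth functions. Every \ka\ morphism is polarized. A \emph{family} is a smooth proper map with connected fibers of dimension $n\ge1$. It is \emph{effectively parameterized} if the local maps to the Kuranishi spaces are finite. This holds if the Kodaira-Spencer maps are injective, or if every fiber occurs only countably often.

\begin{theorem}\label{T:main}
Let $f:X\to S$ be an effectively parameterized, polarized family of non-uniruled compact \ka\ manifolds over a weakly normal space, for instance a normal one. Then every relatively compact open subset of $S$ is \ka. In particular, $S$ is \ka\ if it is compact.
\end{theorem}

\begin{corollary}\label{C:moduli}
Let $\cM_0\subset\cM$ be the union of the components on which $b_1=0$. Every relatively compact open subset of the weak normalization of $\cM_0$ is \ka.
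\end{corollary}

The \ka\ forms are regularizations of a closed positive current $\omega^{WP}$ with locally bounded potentials. It depends only on the polarized family and on two real parameters. For Calabi-Yau manifolds it is a multiple of the classical \wpe\ form, which Choi and Schumacher \cite{CS} extended across singular fibers. The extension holds in general.

\begin{theorem}\label{T:ext}
Let $f:X\to S$ be a polarized, proper, surjective map of connected complex manifolds with connected fibers. Suppose that the fibers over the set $S'$ of regular values are not uniruled, and let $S_0\Subset S$ be open. For suitable parameters, $\omega^{WP}$ is defined on all of $S_0\cap S'$ and extends to $S_0$ as a closed positive current. It is strictly positive near every point of $S_0\cap S'$ where the Kodaira-Spencer map is injective.
\end{theorem}

\begin{corollary}\label{C:surface}
If moreover $S$ is a compact surface, and the Kodaira-Spencer map is injective at one point of $S'$, then $S$ is \ka.
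\end{corollary}

We follow the scheme of \cite{CS}, which goes back to Berndtsson and P\u aun \cite{BP,Pau}. Fiberwise canonical volume forms have positive curvature on the total space. Their total mass bounds their potentials from above, whatever the singularities of the degeneration, and so the curvature extends. We apply this to the twisted \ke\ volume forms of the classes $K_{X_s}+a[\omega]$. A large value of $a$ gives strict positivity. The result depends on a \ka\ form in the polarization, and we minimize over this form. The infimum is kept finite by a second, small value of $a$, for which the class is only big. This is where non-uniruledness is needed.

Several other ideas are borrowed. The use of a small multiple of the polarization is modeled on \cite{Vie}. The functionals are of the type studied in \cite{Ber13}. The minimization combines Kiselman's minimum principle with a step of Rubinstein's Ricci iteration. For big classes we rely on the recent theorems of Ou \cite{Ou} and of Hacon and Xie \cite{HX}. Plurisubharmonic variation of singular twisted \ke\ metrics is the subject of the work of Li, P\u aun, Wang and Zhou \cite{LPWZ} on the invariance of plurigenera. We prove the version that we need (Proposition~\ref{P:psh}) and claim no priority for it.

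Our parameters depend on a compact subset of the base, so we do not obtain one \ka\ form on a whole non-compact component of $\cM$. The assumption $b_1=0$ in Corollary~\ref{C:moduli} only serves to identify our polarizations with the cohomological ones of \cite{Fuj,Sch84}.

\section{Preliminaries}

\subsection{Background forms and uniform estimates}
We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and $\kappa_v=\kappa+dd^cv$, and refer to \cite{GZ} for standard pluripotential theory. Let $\PH$ be the sheaf of real parts of holomorphic functions. A \ka\ form on a complex space is given by smooth strictly psh local potentials with differences in $\PH$. Its class lies in $H^1(\PH)$. We use the following facts.

\begin{itemize}
\item[(K)] If a class is \ka\ on an analytic subset $Z$ near a compact set $K\subset Z$, then it is \ka\ near $K$ in the ambient space \cite[Prop.~3.3(i) and its proof]{DP}.
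\item[(V)] If $\kappa$ is a \ka\ form on a complex space, every compact $n$-dimensional analytic subset has a neighborhood on which $\kappa^{n+1}=dd^c\Xi$, with a smooth real form $\Xi$ \cite[Thm.~2]{Var}.
\item[(D)] On a compact \ka\ manifold $(Y,\sigma)$ with non-empty smooth boundary, every smooth positive volume form is that of a \ka\ form $\sigma_\Phi$, with $\Phi$ smooth and $\Phi|_{\partial Y}=0$ \cite{Bou}.
\end{itemize}
For a \ka\ family over the closed unit disc, (D) permits any smooth boundary values that are \ka\ potentials on the fibers. One extends them with a cut-off function of the coordinate $t$ and adds $C(|t|^2-1)$.

Let $\kappa\ge0$ be a closed $(1,1)$-form on a compact \ka\ $n$-fold with $V_\kappa=\int\kappa^n>0$. The energy of a bounded $\kappa$-psh function is
$$
E_\kappa(v)=\frac1{(n+1)V_\kappa}\sum_{j=0}^n\int v\,\kappa_v^j\we\kappa^{n-j}.
$$
It satisfies
\begin{equation}\label{E:concave}
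E_\kappa(v')\le E_\kappa(v)+V_\kappa^{-1}\int(v'-v)\,\kappa_v^n .
\end{equation}
Suppose that $\kappa\ge 0$ and a locally bounded $\kappa$-psh function $v$ are given on the \ka\ total space of a family $g$ over a manifold. Then the fiberwise energy is a quasi-psh function on the base, and
\begin{equation}\label{E:ddcE}
dd^cE_\kappa(v)=\frac{g_*(\kappa_v^{n+1}-\kappa^{n+1})}{(n+1)V_\kappa}.
\end{equation}
This follows from the smooth case by decreasing regularization.

Now let $f:X\to S$ be a polarized family of non-uniruled manifolds. We work near a point $s_0$ and shrink $S$ freely. Constants do not depend on $s$. Let $\omega$ be a \ka\ form on $X$ that represents the polarization. We regard a smooth metric on $K_{X/S}$ as a family $\Omega$ of volume forms on the fibers, with curvature $\theta=dd^c\log\Omega$.

The parameters are numbers $0<\ve\le A$ such that $\theta+A\omega$ is \ka\ and
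\begin{equation}\label{E:skoda}
\int_{X_s}e^{-\ve\vp}\,\Omega\le C\quad\text{for all $\omega$-psh $\vp$ on $X_s$ with }\sup\vp=0 .
\end{equation}
They exist by the uniform form of Skoda's theorem, applied in finitely many product charts. The next estimate and its proof are due to Di Nezza, Guedj and Lu \cite{DGL}.

\begin{lemma}\label{L:MT}
Let $k\ge\ve$, and let $\vp$ be a smooth \ka\ potential on $X_s$ with $\sup\vp=0$. With $J=-E_\omega(\vp)\ge0$,
$$
\log\int_{X_s}e^{-k\vp}\,\Omega\le C+(n+1)\,\ve\,(k/\ve)^{n+1}J .
$$
\end{lemma}

\begin{proof}
Let $\lambda=k/\ve$, and let $v$ be the largest $\omega$-psh function below $\lambda\vp$. By \cite{Ber19}, $\omega_v^n=\mathbf 1_{\{v=\lambda\vp\}}\omega_{\lambda\vp}^n\le\lambda^n\omega_\vp^n$. Hence
$$
\sup v\ge V_\omega^{-1}\lambda^{n+1}\int\vp\,\omega_\vp^n\ge-(n+1)\lambda^{n+1}J .
$$
Since $e^{-k\vp}\le e^{-\ve v}$, the claim follows from \eqref{E:skoda}.
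\end{proof}

\subsection{Curvature of fiberwise twisted \ke\ metrics}
Let $g:Y\to\Delta$ be a family over a disc. Let $\rho$ be a smooth closed $(1,1)$-form on $Y$, positive on the fibers, such that
\begin{equation}\label{E:twisted}
\beta:=\rho-dd^c\log(\rho^n|_{\rm fibers})\ge0 .
\end{equation}
Write $\rho^{n+1}=(n+1)\,c\,\rho^n\we dd^c|t|^2$, and let $\xi$ be the horizontal lift of $\partial/\partial t$. The formula of Schumacher and P\u aun \cite{Sch12,Pau} is $(1+\Box)c=|\bar\partial\xi|_\rho^2+\beta(\xi,\bar\xi)$, where $\Box\ge0$ is the Laplacian of the fibers. It implies
\begin{equation}\label{E:SP}
\rho\ge0,\qquad g_*\rho^{n+1}\ge(n+1)\Big(\int_{Y_t}|\bar\partial\xi|^2_\rho\,\rho^n\Big)\,dd^c|t|^2 .
\end{equation}
The form $\bar\partial\xi$ represents the Kodaira-Spencer class.

\subsection{Deformations of non-uniruled manifolds}\label{S:def}
We recall some results of \cite{Fuj,Sch84}. For non-uniruled \ka\ manifolds, $h^0(X_s,T_{X_s})$ is constant under small deformations. The space $\cM$ is locally the quotient of the base of the polarized Kuranishi family by a finite group, and this family is versal at all its points.

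Let $\bm:S\to H^1(X_{s_0},T_{X_{s_0}})$ be the map to the Kuranishi space of $X_{s_0}$. There is $c>0$ with the following property. For every holomorphic disc in $S$ near $s_0$, and every representative $B$ of its Kodaira-Spencer class,
\begin{equation}\label{E:KS}
\|B\|^2_{L^2(\omega)}\ge c\,|\partial\bm/\partial t|^2 .
\end{equation}
Indeed, Kuranishi's construction gives representatives $B_s(\zeta)$ that depend continuously on $s$ and on $\zeta=\partial\bm/\partial t$. If \eqref{E:KS} failed, there would be $s_j\to s_0$, unit vectors $\zeta_j\to\zeta$, and vector fields $\xi_j$ with $B_{s_j}(\zeta_j)-\bar\partial\xi_j\to0$ in $L^2$. Take $\xi_j$ orthogonal to the holomorphic vector fields. As $h^0(T_{X_s})$ is constant, the $\xi_j$ are bounded in $W^{1,2}$. In the limit $B_{s_0}(\zeta)$ would be exact, although it represents $\zeta\neq0$.

\subsection{Canonical models in families}
By \cite{Ou}, $K_{X_{s_0}}$ is pseudo-effective. So $K_{X_{s_0}}+a[\omega]$ is big for every $a>0$. Hacon and Xie \cite{HX} prove that its minimal model program with scaling of $[\omega]$ can be run and terminates. On the last model the class is the pull-back of a \ka\ class under a bimeromorphic contraction, whose target is generalized klt and so has rational singularities. We extend this program to the family.

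\begin{proposition}\label{P:model}
Let $a>0$. After shrinking $S$ there exist a flat proper map $X^a\to S$ with normal fibers, a \ka\ form $\kappa$ on $X^a$, a common Zariski open subset $U$ of $X$ and $X^a$, and a smooth function $h$ on $U$, with the following properties.
\begin{itemize}
\item[(i)] Each $X^a_s\setminus U$ has codimension at least two in $X^a_s$. On $U$,
$$
\kappa=\theta+a\omega+dd^ch,\qquad h\le C,\qquad \kappa^n|_{\rm fibers}\le Ce^h\Omega .
$$
\item[(ii)] After base change to a manifold $T$ there is, locally over $T$, a \ka\ common resolution $Y$ of $X_T$ and $X^a_T$ on which $h-\log|s_{F_0}|^2$ is smooth. Here $F_0$ is an effective $\RR$-divisor, exceptional over $X^a_T$.
\item[(iii)] After such a base change, any two choices of $X^a$ are isomorphic. The two functions $h$ differ by a continuous function on $X^a_T$ that is smooth on a resolution.
\end{itemize}
\end{proposition}

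\begin{proof}
The $i$-th step on the central fiber contracts a ray on which $K+t_i\alpha_i$ vanishes, where $t_i>a$ and $\alpha_i$ is the transform of $[\omega]$. So it is a step of the $K$-program, and the models are terminal. Suppose that the $i$-th model has been extended to a flat space $X_i\to S$. Suppose also that $X_i$ carries a class $\alpha_i$ and a $\mathbb Q$-line bundle $K_i$, which equals the relative canonical bundle where $X_i\to S$ is smooth. We start with $X$ itself.

The contraction has vanishing higher direct images of $\cO$. By \cite[11.4]{KM} it extends to $g:X_i\to W$ with $W$ flat over $S$, and $Rg_*\cO=\cO_W$. Hence $R^1g_*\PH$ injects into $R^2g_*\RR$. Also $g_*\PH=\PH$, since a section of $\PH$ near a fiber is constant on the fiber, so that its normalized holomorphic primitives glue. On the central fiber $K_i+t_i\alpha_i$ is a pull-back. Its image in $R^2g_*\RR$ thus vanishes near $W_{s_0}$, and after shrinking $K_i+t_i\alpha_i=g^*\gamma$.

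We claim that, for divisible $m$, the sheaf $g_*\cO(mK_i)$ is $S$-flat and commutes with base change at the points of $W_{s_0}$. Embed $W$ locally in the product of $S$ and a ball. Represent $Rg_*\cO(mK_i)$ there by a complex $P^\bullet$ of finite free modules, compatibly with base change. Take a disc $\Delta\to S$ centered at $s_0$. We use the extension theorem of Kawamata and Nakayama \cite{Kaw}, \cite[Ch.~VI]{Nak}: for a projective bimeromorphic map over $\Delta$, pluricanonical sections extend from a non-exceptional central fiber with canonical singularities, locally on the target. It shows that $H^1(P^\bullet_\Delta)$ has no $t$-torsion. Neither has $\operatorname{coker}(P^0_\Delta\to P^1_\Delta)$, whose quotient by $H^1(P^\bullet_\Delta)$ lies in $P^2_\Delta$. So every disc factors through Hironaka's flattener \cite{Hir} of $\operatorname{coker}(P^0\to P^1)$. Since $S$ is reduced, this cokernel is flat. Therefore $H^0(P^\bullet)$ commutes with base change. It is flat because $H^{-1}(P^\bullet|_{s_0})=0$.

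Choose $m$ such that, on the central fiber, the relative section algebra of $mK_i$ is generated in degree one. Let $g^+:X_{i+1}\to W$ be the Proj of the algebra generated by $g_*\cO(mK_i)$. By the claim and Nakayama's lemma, $X_{i+1}$ is flat near its central fiber, which is the next model. Put $K_{i+1}=\frac1m\cO(1)$. It has the required property, because $g^+$ is fiberwise an isomorphism in codimension one. Define $\alpha_{i+1}$ by $K_{i+1}+t_i\alpha_{i+1}=g^{+*}\gamma$.

The final contraction extends in the same way to $X_l\to X^a$, and $K_l+a\alpha_l$ descends. By (K) the descended class contains a \ka\ form $\kappa$. Let $U$ be the set where all the maps are isomorphisms. Normality and the codimension bound hold on the central fiber, hence on nearby fibers.

Let $\Omega_i$ be the volume forms of a smooth metric on $K_i$, and write $\Omega_{i+1}=e^{h_i}\Omega_i$. Up to a smooth function on $X_{i+1}$, we have locally $h_i=\frac1m\log\sum|\sigma_j|^2$, with generators $\sigma_j$ of $g_*\cO(mK_i)$. So $h_i\le C$. The equation in (i) holds with
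$$
h=\sum_i(1-a/t_i)\,h_i+(\text{smooth functions on the $X_i$}).
$$
This gives (ii), $h\le C$, and $\Omega_l\le Ce^h\Omega$. Let $z_1,\dots,z_n$ be local holomorphic functions on $X_l$. A power of $dz_1\we\dots\we dz_n$ extends to a section of a multiple of $K_l$, by Hartogs' theorem for flat families of normal spaces. Hence $\kappa^n\le C\Omega_l$, and (i) follows.

For two choices, $[\kappa]+F_0=[\tilde\kappa]+\tilde F_0$ on a common resolution. The negativity lemma gives $F_0=\tilde F_0$. The maps to the two models then contract the same curves, so the models agree. The function $h-\tilde h$ is smooth on the resolution. It is pluriharmonic, hence constant, on the fibers over $X^a_T$.
\end{proof}

For $a=A$ we take $X^a=X$ and $h=0$. By (V), integration of $\Xi$ over the fibers gives a continuous function $p_a$ on $S$. After base change it satisfies
$$
dd^cp_a=\frac{g_*\kappa^{n+1}}{(n+1)V_\kappa}
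$$
wherever $g:Y\to T$ is smooth. We define $p_0$ in the same way from $(X,\omega)$.

Put $F=F_0+K_{Y/X_T}$, which we may assume to have simple normal crossing support. Let $T^\circ\subset T$ be a dense Zariski open set over which $(Y,F)$ is log smooth and each $F_t$ is exceptional over $X^a_t$. For a disc in $T^\circ$ we always use the restriction of $Y$.

\section{Extension of the curvature form of the\\ twisted relative canonical bundle}

For a continuous function $\vp$ on $X_s$ set
$$
\cL_a(s,\vp)=\sup_v\Big(E_\kappa(v)-\log\int_{X_s}e^{v+h-a\vp}\,\Omega\Big),
$$
where $v$ runs over the bounded $\kappa$-psh functions on a resolution of $X^a_s$. By \cite{EGZ} there is a unique such function with
\begin{equation}\label{E:KE}
V_\kappa^{-1}\kappa_v^n=e^{v+h-a\vp}\,\Omega=:\nu_a(\vp).
\end{equation}
By \eqref{E:concave} and Jensen's inequality this solution attains the supremum, so that $\cL_a(s,\vp)=E_\kappa(v)$. The same two inequalities give
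\begin{equation}\label{E:tangent}
\cL_a(s,\vp')\le\cL_a(s,\vp)+a\int(\vp'-\vp)\,\nu_a(\vp).
\end{equation}

We first prove positivity over $T^\circ$. The density in \eqref{E:KE} vanishes along $F$, which contributes with the wrong sign to \eqref{E:twisted}. Since $F$ is exceptional, this contribution is small after integration against a geodesic. The argument is inspired by \cite{BB}.

\begin{proposition}\label{P:psh}
Let $\vp$ be a smooth $\omega$-psh function on $X_T$. Over $T^\circ$ the solutions of \eqref{E:KE} form a locally bounded $\kappa$-psh function on $Y$. Consequently $\cL_a(\cdot,\vp)+p_a$ is psh on $T^\circ$.
\end{proposition}

\begin{proof}
Write the equation as $\kappa_v^n=e^{v+\ell}\Omega_Y$. Here $\Omega_Y$ is a smooth positive relative volume form, and $\ell=\log|s_F|^2\le0$. With $dd^c\ell=[F]-\theta_F$ we have
\begin{equation}\label{E:adj}
dd^c\log\Omega_Y+a\omega_\vp=\kappa+\theta_F .
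\end{equation}
By Proposition~\ref{P:model}(i), a sufficiently negative constant is a subsolution, so $v$ is locally bounded below. The total mass and Jensen's inequality bound the mean of $v$ on a fiber from above, hence also its supremum.

Let $t_j\to t$. In product charts, every $L^1$-limit of the $v|_{Y_{t_j}}$ is a subsolution on $Y_t$. This is seen by passing to regularized suprema of tails of a subsequence that converges almost everywhere. Such a limit is therefore at most $v|_{Y_t}$. By Hartogs' lemma $v$ is upper semicontinuous. It remains to prove the mean value inequality, and we restrict to a closed disc $\{|t|\le1\}$ in $T^\circ$.

\emph{Auxiliary equations.} Choose a \ka\ form $\eta$ on $Y$ such that $\eta+\theta_F$ is \ka. For small $b>0$ put $\kappa_b=\kappa+b\eta$ and $\kappa_b'=\kappa_b+b\theta_F$. Take a smooth function $\ell_b\ge\ell$ with $e^{\ell_b}\le e^\ell+e^{-1/b}$. Let $v_b$ be the smooth fiberwise solution of
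$$
(\kappa_b+dd^cv_b)^n=e^{v_b+\ell_b}\Omega_Y .
$$
Since $(\kappa_b+dd^cv)^n\ge\kappa_v^n+b^n\eta^n$, the function $v$ is a subsolution for small $b$. Thus $v\le v_b\le C$. As above, the limits of $v_b$ on a fiber are subsolutions of the original equation. So $v_b\to v$ in $L^1$ on each fiber.

By (D) there is a \ka\ form $\sigma=\kappa_b+dd^c\Phi$ on the total space with
$$
\sigma^{n+1}=b^{n+1}\eta^{n+1},\qquad \Phi=v_b\ \text{ for }|t|=1 .
$$
Constants are subsolutions and $\Delta_\eta\Phi\ge-C$, so $|\Phi|\le C$. Finally solve on each fiber
$$
(\kappa_b'+dd^cw)^n=e^{\Phi+(w-\Phi)/b}\,\Omega_Y ,
$$
and put $\sigma'=\kappa_b'+dd^cw$. By \eqref{E:adj}, the form $\rho=\sigma'/b$ satisfies \eqref{E:twisted} with $\beta=a\omega_\vp+b\eta+(b^{-1}-1)\sigma$. Hence $\sigma'\ge0$ on the total space.

The integrals $\int_{Y_t}e^{(w-\Phi)/b}\Omega_Y$ are bounded. So $w\le C$, and $(w-\Phi)_+\to0$ in $L^1(Y_t)$. Hartogs' lemma yields
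\begin{equation}\label{E:bdry}
\limsup_{b\to0}w\le v\quad\text{pointwise over }|t|=1 .
\end{equation}

\emph{An integral estimate.} Put
$$
Q=(w-\Phi)/b-\ell,\qquad I(t)=\int_{Y_t}Q_+\,\sigma^n .
$$
Then $\sigma'=\sigma+b\,dd^cQ$ outside $F$, and $\sigma'^n=e^{Q+\Phi+\ell}\Omega_Y$ on the fibers. Also $Q\to+\infty$ along $F$. We claim that $I(0)\to0$ as $b\to 0$.

Let $|t|=1$. At a minimum of $Q$ on $Y_t$ we have $\sigma'\ge\sigma$, so $Q\ge\ell_b-\ell$ there. Thus $0\le Q\le C/b-\ell$ on $Y_t$. The masses of $\sigma^n$ and $\sigma'^n$ differ by $O(b)$. Using $Q\le e^Q-1$ we get
$$
I(t)\le\int_{Y_t}(e^Q-1)e^{\Phi+\ell}\Omega_Y+O(b^{-1}e^{-1/b})=O(b).
$$

The function $\Phi+b\ell+bQ_+=\max(w,\Phi+b\ell)$ is $\kappa_b'$-psh. Therefore $dd^cQ_+\ge-\sigma/b-[F]$. The function $I$ is continuous. With $G=-\log|t|^2$, Green's formula gives
$$
I(0)\le O(b)+\frac1b\int_YG\,\sigma^{n+1}+\int_FG\,\sigma^n .
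$$
The middle term is $O(b^n)$. Since $F_t$ is exceptional, $\kappa^{n-1}$ vanishes on $F_t$ and $\kappa^n$ vanishes on $F$. So the last term equals
$$
O(b)+\int G\,dd^ce,\qquad e(t)=\sum_{j=0}^{n-1}\int_{F_t}\Phi\,\sigma^j\we\kappa_b^{n-1-j}.
$$
Moreover $|e|\le C\int_{F_t}\kappa_b^{n-1}=O(b)$. Green's formula for $e$ proves the claim.

\emph{The central fiber.} Fix $\tau>0$. The set $B=\{Q<\tau\}\subset Y_0$ is relatively compact in $Y_0\setminus F$, and the comparison principle gives $\int_B\sigma^n\le\int_B\sigma'^n$. By the claim, the mass of $\sigma^n$ outside $B$ tends to zero. Hence so does that of $\sigma'^n$. On $B$,
$$
Q+\Phi+\ell=w+(1-b)(Q+\ell)\le w+\tau+(1-b)\ell .
$$
The function $v$ is $\kappa_b'$-psh. The comparison principle on $D=\{w<v-2\tau\}\subset Y_0$ now gives
$$
\int_De^{v+\ell}\Omega_Y\le\int_D\sigma'^n\le e^{-\tau}\int_De^{v+(1-b)\ell}\Omega_Y+o(1).
$$
So the measure of $D$ tends to zero, for each $\tau$. Along a sequence $b\to0$ we therefore have $\liminf w\ge v$ almost everywhere on $Y_0$.

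Let $\phi$ be a potential of $\kappa$ in a product chart. Consider a holomorphic section over the disc that lies in this chart, and its small translates in the fiber direction. For almost every translate, $\sigma'\ge0$, \eqref{E:bdry} and Fatou's lemma give the mean value inequality for $\phi+v$. Average over the translates and let their size tend to zero. Since $\phi+v$ is upper semicontinuous and psh on the fibers, the inequality holds for the section itself. Thus $\phi+v$ is psh. The last assertion follows from \eqref{E:ddcE}.
\end{proof}

For the rest of this section $f$ is as in Theorem~\ref{T:ext}. We shrink $S$ to a small ball, possibly around a singular value. The form $\omega$ is \ka\ on $X$, and $\Omega$ comes from a smooth metric on $K_X\otimes f^*K_S^{-1}$. The following estimate is the one of \cite{Pau,CS}.

\begin{proposition}\label{P:sup}
There is a constant $C$ such that $\psi\le C$ for all $s\in S'$ and all $(\theta+a\omega)$-psh functions $\psi$ on $X_s$ with $\int_{X_s}e^\psi\Omega\le1$.
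\end{proposition}

\begin{proof}
Take concentric coordinate balls $B'\Subset B$ in $X$. Let $\lambda_s$ be the measure on $B_s=B\cap X_s$ given by the quotient of the Euclidean volume forms of $X$ and $S$. Let $\phi$ be the sum of $\psi$ and a bounded potential of $\theta+a\omega$ on $B$. Then $\phi$ is psh and $\int_{B_s}e^\phi d\lambda_s\le C$.

Let $x\in B'\cap X_s$ with $\phi(x)>-\infty$. The Ohsawa-Takegoshi theorem gives $g_m\in\cO(B_s)$ with
$$
\int_{B_s}|g_m|^2e^{-(m-1)\phi}d\lambda_s\le1,\qquad |g_m(x)|^2\ge c\,e^{(m-1)\phi(x)} .
$$
Here $c>0$ may depend on $s$ and $x$, but not on $m$. H\"older's inequality gives $\int_{B_s}|g_m|^{2/m}d\lambda_s\le C$. By the $L^{2/m}$ extension theorem (\cite[Prop.~0.2]{BP}, in the form used in \cite{Pau,CS}), $g_m$ has an extension $G_m\in\cO(B)$ with
$$
\int_B|G_m|^{2/m}\le C_0\int_{B_s}|g_m|^{2/m}d\lambda_s ,
$$
where $C_0$ is independent of $m$ and $s$. The mean value inequality on $B$ bounds $|g_m(x)|^{2/m}$ uniformly. Let $m\to\infty$.
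\end{proof}

The same statement holds for a smooth family over any base, by the mean value inequality in product charts.

Let $S^\circ\subset S'$ be the union of the sets $T^\circ$ for a countable covering of $S'$ by small balls $T$. Its complement in $S$ is closed and pluripolar. So $S^\circ$ is connected, and psh functions on it that are locally bounded above in $S$ extend to $S$. Solve \eqref{E:KE} with $\vp=0$ and put $\psi=v+h$. By Proposition~\ref{P:model}(iii), neither $\psi$ nor the current $R_a=dd^c(\cL_a(\cdot,0)+p_a)$ on $S^\circ$ depends on the local models.

\begin{theorem}\label{T:curv}
The current $\Theta=\theta+a\omega+dd^c\psi$ extends to $X$ as a closed positive current. Locally on $S$ there is a psh function $q_a$ with $0\le R_a\le dd^cq_a$ on $S^\circ$.
\end{theorem}

\begin{proof}
The first assertion follows from Propositions~\ref{P:psh} and \ref{P:sup}. Subtract a constant so that $\psi\le0$, and choose a \ka\ form $\chi=\theta+a'\omega$ with $a'\ge a$. For $s\in S^\circ$ the number
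$$
M=\sum_{j=0}^n\int_{U\cap X_s}\chi_\psi^j\we\chi^{n-j}
$$
is a sum of intersection numbers on $Y_s$. So it is independent of $s$. With $\psi_k=\max(\psi,-k)$, plurifine locality gives
$$
e_k(s):=\sum_{j=0}^n\int_{X_s}(\psi_k+k)\,\chi_{\psi_k}^j\we\chi^{n-j}-kM=\sum_{j=0}^n\int_{U\cap X_s}\psi_k\,\chi_\psi^j\we\chi^{n-j}.
$$
These functions decrease to a function $e\le0$. It is finite by the Chern-Levine-Nirenberg inequality on $Y_s$. By \eqref{E:ddcE},
$$
dd^ce_k+f_*\chi^{n+1}=f_*\chi_{\psi_k}^{n+1}\ge f_*\big(\mathbf 1_{U\cap\{\psi>-k\}}\Theta^{n+1}\big).
$$
The right-hand side tends to $(n+1)V_\kappa R_a$, because $\kappa_v^{n+1}$ does not charge analytic sets. The closed positive current $f_*\chi^{n+1}$ has a local psh potential $q$ on $S$. So $e+q$ is psh on $S^\circ$ and bounded above. Its extension, divided by $(n+1)V_\kappa$, is $q_a$.
\end{proof}

\section{Construction and extension of the \wpe\ current}

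We return to a smooth polarized family over a reduced space. With $N=(n+1)(A/\ve)^{n+1}+1$, put
\begin{gather*}
\cD_a(s,\vp)=\cL_a(s,\vp)+p_a(s)-a\big(E_\omega(\vp)+p_0(s)\big),\\
\cF=\cD_A+N\cD_\ve,\qquad \Psi(s)=\inf_\vp\cF(s,\vp).
\end{gather*}
The infimum is taken over the smooth \ka\ potentials of $\omega$ on $X_s$. The functional $\cF$ is unchanged when a constant is added to $\vp$, and it is Lipschitz for the supremum norm.

\begin{proposition}\label{P:bounded}
The function $\Psi$ is bounded near $s_0$. There is a constant $C_1$ such that the infimum may be restricted to potentials with $|\vp|<C_1$.
\end{proposition}

\begin{proof}
By \eqref{E:concave}, Jensen's inequality and Proposition~\ref{P:model}(i),
$$
E_\kappa(v)\le\log\Big(V_\kappa^{-1}\int e^v\kappa^n\Big)\le C+\log\int e^{v+h}\Omega .
$$
So $\Psi(s)\le\cF(s,0)\le C$. The choice $v=0$ gives $\cL_a(s,\vp)\ge-C-\log\int e^{-a\vp}\Omega$. For $\sup\vp=0$, \eqref{E:skoda} and Lemma~\ref{L:MT} then give $\cF\ge\ve J-C$. Hence $\Psi$ is bounded.

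Suppose that $\sup\vp=0$ and $\cF(s,\vp)\le\Psi(s)+1$. Then $J\le C$. For $a=\ve$ and $a=A$, the solution of \eqref{E:KE} satisfies $\int e^{v+h}\Omega\le1$, so $v+h\le C$ by Proposition~\ref{P:sup}. The probability measure
$$
\nu=\frac{A\,\nu_A(\vp)+N\ve\,\nu_\ve(\vp)}{A+N\ve}
$$
is therefore at most $Ce^{-A\vp}\Omega$. By Lemma~\ref{L:MT} its density is bounded in $L^2$. By Ko\l odziej's theorem, which is uniform in $s$ \cite{DGG}, the equation $\omega_{\vp'}^n=V_\omega\nu$ has a continuous solution with $|\vp'|\le C$. From \eqref{E:concave} we get $E_\omega(\vp')-E_\omega(\vp)\ge\int(\vp'-\vp)\nu$. Together with \eqref{E:tangent} this yields $\cF(s,\vp')\le\cF(s,\vp)$. Finally, $\vp'$ is a uniform limit of smooth \ka\ potentials.
\end{proof}

\begin{proposition}\label{P:intrinsic}
For fixed $A$ and $\ve$, a change of the other choices changes $\Psi$ by a continuous function whose pull-back to any manifold is pluriharmonic. The construction commutes with base change.
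\end{proposition}

\begin{proof}
All the data can be pulled back. A change of $\Omega$ is absorbed by $h$. If $\omega$ is replaced by $\omega_u$, replace $\vp$ by $\vp-u$ and $h$ by $h-au$. This leaves $\cL_a$ unchanged and lowers the energy of $\vp$ by $E_\omega(u)$. If the model is changed, then by Proposition~\ref{P:model}(iii) the pair $(\kappa,h)$ becomes $(\kappa_u,h+u)$ over a resolution of $S$. This lowers $\cL_a$ by $E_\kappa(u)$.

These corrections do not depend on $\vp$. They are fiber integrals of continuous forms on flat families, so they are continuous on the resolution, and hence on $S$. By \eqref{E:ddcE} they cancel the changes of $p_0$ and $p_a$, up to a function that is pluriharmonic on $T^\circ$. By continuity it is pluriharmonic on $T$.
\end{proof}

\begin{proposition}\label{P:min}
There is $c>0$ such that, for every holomorphic map from a small ball $T$ to $S$ near $s_0$, the function $\Psi-c|\bm|^2$ is psh on $T^\circ$.
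\end{proposition}

\begin{proof}
A smooth \ka\ potential on one fiber extends to nearby fibers. It becomes $\omega$-psh after adding a smooth function on $T$. By Proposition~\ref{P:psh}, $\cF$ is upper semicontinuous along such an extension. Hence $\Psi$ is upper semicontinuous on $T^\circ$.

Take a closed disc $\{|t|\le1\}$ in $T^\circ$, a continuous function $u>\Psi$ on its boundary, and $\delta>0$. We denote the mean over the boundary by $\langle\cdot\rangle$. The circle is covered by finitely many arcs carrying smooth families of \ka\ potentials with $|\vp|<C_1$ and $\cF<u$. Glue them by a partition of unity that takes only the values $0$ and $1$ outside a set of small measure. Since $\cF$ is bounded on potentials with $|\vp|\le C_1$, we obtain smooth boundary values with $\langle\cF\rangle\le\langle u\rangle+\delta$.

Fix a smooth volume form $dV$ on the total space over the disc. By (D), the boundary values extend to a function $\vp$ with $\omega_\vp>0$ and $\omega_\vp^{n+1}=\delta\,dV$. For small $\delta$, comparison with $|t|^2-1-C_1$ gives $\vp\ge-1-C_1$. The function $V_\omega^{-1}\int_{X_t}\vp\,\omega^n+(n+1)p_0$ is subharmonic, and $p_0$ is bounded. This bounds the means of $\vp$ on the fibers from above. So $|\vp|\le C$, with $C$ independent of the disc and of $\delta$.

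Let $v$ solve \eqref{E:KE} for $a=A$. The maximum principle gives $|v|\le C$. P\u aun's Laplacian estimate \cite[Thm.~10.1]{BBEGZ} states that $\kappa_v\le Ce^{-A\vp}\omega$ on the fibers. Its constant depends only on the background geometry and on the bounds $|\vp|\le C$ and $dd^c\vp\ge-\omega$. With \eqref{E:KE} we get $C^{-1}\omega\le\kappa_v\le C\omega$ on the fibers.

The form $\rho=\kappa_v$ satisfies \eqref{E:twisted} with $\beta=A\omega_\vp$. So \eqref{E:ddcE}, \eqref{E:SP} and \eqref{E:KS} give
$$
dd^c\big(\cL_A(t,\vp)+p_A\big)\ge c\,dd^c|\bm|^2
$$
with a uniform $c>0$. The function $\cL_\ve(t,\vp)+p_\ve$ is subharmonic by Proposition~\ref{P:psh}. Also $dd^c(E_\omega(\vp)+p_0)=O(\delta)$. Therefore
$$
\Psi(0)-c|\bm(0)|^2\le\cF(0,\vp)-c|\bm(0)|^2\le\langle u-c|\bm|^2\rangle+O(\delta).
$$
Let $\delta\to0$, and let $u$ decrease to $\Psi$.
\end{proof}

Since $\Psi$ is bounded, $\Psi-c|\bm|^2$ agrees almost everywhere on $T$ with a psh function. Over a smooth base we define $\omega^{WP}=dd^c\Psi$. This closed positive current has locally bounded potentials. It is strictly positive where the Kodaira-Spencer map is injective.

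For Calabi-Yau fibers, take for $\Omega$ the Ricci-flat volume forms of mass one. Then $\cL_a\ge aE_\omega$, with equality at the Ricci-flat metric. So $f^*\omega^{WP}=(N+1)\theta$, and we recover the form studied in \cite{CS}.

\begin{proof}[Proof of Theorem~\ref{T:ext}]
We first choose the parameters. It suffices to do so over a small ball in $S$. There $\theta+A\omega$ is \ka\ for large $A$. For every point $x$ over the ball, a cut-off of $\gamma\log|z-x|^2$ is an $\omega$-psh function $u$, with $\gamma>0$ independent of $x$. So on a regular fiber the Lelong numbers of every $\omega$-psh function $\vp$ are at most
$$
\gamma^{1-n}\int_{X_s}\omega_\vp\we\omega_u^{n-1}=\gamma^{1-n}V_\omega .
$$
By the uniform Skoda theorem, \eqref{E:skoda} holds locally on $S'$ with one and the same $\ve$. Its constant may blow up near singular values, but $N$ does not involve this constant. Thus $\omega^{WP}$ is defined on $S_0\cap S'$.

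On the ball, $\Psi-\cF(\cdot,0)$ is a well-defined non-positive function on $S'$. Since $dd^cp_0\ge0$, Theorem~\ref{T:curv} gives
$$
0\le\omega^{WP}\le dd^c\big(\Psi-\cF(\cdot,0)+q_A+Nq_\ve\big)\quad\text{on }S^\circ .
$$
The potential on the right is bounded above, so it extends as a psh function. The current $\omega^{WP}$ does not charge $S'\setminus S^\circ$. Hence it has locally finite mass near $S\setminus S'$. By the Skoda-El Mir theorem its extension by zero is closed.
\end{proof}

\section{Application to moduli spaces}

\subsection{From bounded potentials to \ka\ forms}

\begin{lemma}\label{L:PH}
Let $u$ be a continuous function on a weakly normal space $S$. If its pull-back to a resolution $\pi:\tilde S\to S$ is pluriharmonic, then $u$ is a section of $\PH$.
\end{lemma}

\begin{proof}
Near each point $y$ of a fiber $\pi^{-1}(s)$ write $u\circ\pi=\operatorname{Re}g$, with $g$ holomorphic and $\operatorname{Im}g(y)=0$. Each $g$ is constant on the fiber near $y$. So these functions glue near the fiber. On $\tilde S\times_S\tilde S$ the function $g(y)-g(y')$ has real part zero. It is therefore locally constant, and vanishes near $\pi^{-1}(s)\times\pi^{-1}(s)$. Thus $g$ descends to a continuous weakly holomorphic function, which is holomorphic.
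\end{proof}

The next lemma uses the gluing argument of \cite[Prop.~3.3]{DP}.

\begin{lemma}\label{L:glue}
Let $\Psi_i$ be locally bounded functions on an open covering of a complex space $S$, with differences in $\PH$. Suppose that near each point there is a smooth strictly psh function $q$ such that every pull-back of $\Psi_i-q$ to a ball agrees almost everywhere with a psh function. Then every relatively compact open subset of $S$ is \ka.
\end{lemma}

\begin{proof}
By a partition of unity, $\Psi_i=a_i+\phi$, with smooth $a_i$ and a global, locally bounded function $\phi$. Put $\vartheta=dd^ca_i$. We show by induction on $\dim Z$ that the class of $\vartheta$ is \ka\ near each compact subset $K$ of an analytic set $Z\subset S$. By (K) it suffices to prove this on $Z$. The case of dimension zero is clear.

Let $K_1$ be a compact neighborhood of $K$ in $Z$. By induction there is a smooth function $\phi_1$ near $K_1\cap Z_{\rm sing}$ with $\vartheta_{\phi_1}>0$. Near $K_1$, resolve $Z$ by a sequence of blow-ups $\pi$ over $Z_{\rm sing}$. There is an effective divisor $D$ with support $\pi^{-1}(Z_{\rm sing})$ such that $-D$ is $\pi$-ample. For a suitable curvature form $\theta_D$ and small $\tau>0$, the hypothesis shows that $\pi^*\vartheta-\tau\theta_D+dd^c(\phi\circ\pi)$ dominates a hermitian form. Its Lelong numbers vanish. By \cite[Thm.~2]{BK}, over $K_1$ we can replace $\phi\circ\pi$ by a smooth function $\phi_2$ and keep strict positivity.

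The function $\phi_2+\tau\log|s_D|^2$ is smooth and strictly $\vartheta$-psh on $Z_{\rm reg}$, and it tends to $-\infty$ along $Z_{\rm sing}$. For large $C$, its regularized maximum with $\phi_1-C$ is a smooth strictly $\vartheta$-psh function near $K$ in $Z$.
\end{proof}

\subsection{The \ka\ property}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Choose $A$ and $\ve$ for a neighborhood of a given compact set $K\subset S$. By Propositions~\ref{P:bounded} and \ref{P:intrinsic} and Lemma~\ref{L:PH}, we get locally bounded functions $\Psi_i$ with differences in $\PH$.

Let $s_0\in K$. Embed a neighborhood of $s_0$ in a Euclidean space with coordinates $s$. Since $\bm$ is finite, we may assume that it maps this neighborhood properly to a ball. Let $\chi$ be a cut-off function on the ball that equals $1$ near the origin. Then $u=\chi(\bm)^2|s|^2$ has compact support. By the Cauchy-Schwarz inequality,
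$$
dd^cu\ge\tfrac12\chi(\bm)^2dd^c|s|^2-C\,dd^c|\bm|^2
$$
after pull-back to any manifold. Let $\delta>0$ be small. By Proposition~\ref{P:min}, all pull-backs of the $\Psi_i+\delta u$ agree almost everywhere with psh functions, and the hypothesis of Lemma~\ref{L:glue} holds near $s_0$. The average of finitely many such modifications satisfies this hypothesis near $K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:moduli}]
Consider a polarized Kuranishi family in the sense of Section~\ref{S:def}. Since $b_1=0$, we have $R^1f_*\cO=0$, and $R^1f_*\PH$ is the kernel of $R^2f_*\RR\to R^2f_*\cO$. The last sheaf is locally free and the base is reduced. So the cohomological polarization lifts uniquely to $R^1f_*\PH$. By (K) the lift is a polarization in our sense.

Pass to weak normalizations, and fix $A$ and $\ve$ for a compact subset of the moduli space. In each local presentation $S/\Gamma$, average $\Psi$ and the function $u$ of the preceding proof over $\Gamma$. The averages descend to $S/\Gamma$. A map from a ball to $S/\Gamma$ lifts locally to $S$ outside a nowhere dense analytic set. So versality, Proposition~\ref{P:intrinsic} and Lemma~\ref{L:PH} show that the descended potentials have differences in $\PH$. A smooth strictly psh function $q$ on $S/\Gamma$ pulls back to a smooth function with $dd^cq\le C\,dd^c|s|^2$. Hence the modified potentials satisfy the hypothesis of Lemma~\ref{L:glue}, as before.
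\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:surface}]
By Theorem~\ref{T:ext}, $\omega^{WP}\ge\gamma$ on $S$, where $\gamma\ge0$ is a continuous form with $\int\gamma^2>0$. Let $\eta$ be a Gauduchon form. By \cite{Dem}, the Bott-Chern class of $\omega^{WP}$ contains currents with analytic singularities that dominate $\gamma-\delta\eta$, for every $\delta>0$. On a blow-up, remove the divisorial part of such a current. There remains a smooth closed form $\vartheta\ge\gamma-\delta\eta$ with $\int\vartheta\we\eta\le\int\omega^{WP}\we\eta$. For small $\delta$,
$$
\int\vartheta^2\ge\int\gamma^2-O(\delta)>0 .
$$
On a surface with odd $b_1$, closed real $(1,1)$-forms have non-positive square. So $b_1(S)$ is even, and $S$ is \ka\ \cite[Ch.~IV, \S\S2--3]{BHPV}.
\end{proof}

\end{document}
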